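\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\X{\mathbb X}\def\S{\mathbb S}
\def\eps{\varepsilon}\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}
\def\one{\mathbf 1}
\def\seq#1{\langle #1\rangle}
\def\tn#1{|\!|\!|#1|\!|\!|}

\title[The square root problem for nonlocal kinetic operators]{The Kato square root problem for nonlocal kinetic operators with rough kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Kato square root problem for fractional Kolmogorov operators with measurable complex kernels, and for the non-cutoff Boltzmann operator around a background subject only to mass, energy and entropy bounds. The description of the domain persists for powers slightly larger than $1/2$, so that weak solutions have more derivatives than the energy estimate provides. For the first model we find the optimal order of this gain.
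\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Models}
Let $\X$ be $\R^d$ or $\T^d$, and let $s\in(0,1)$. We study operators on $L^2(\R_t\times\X_x\times\R^d_v)$ of the form
$$
Y+L,\qquad Y:=\partial_t+v\cdot\nabla_x ,
$$
where $L$ is a nonlocal diffusion of order $2s$ in $v$ with no regularity in $(t,x)$. The square root problem asks whether the domain of $(Y+L)^{1/2}$ is the energy space, which consists of the functions having half a derivative along $Y$ and finite dissipation.

\subsubsection{Fractional Kolmogorov operator with a rough kernel}
Given a measurable complex function $k(t,x,v,v')$, set
\begin{equation}\label{form}
\seq{\mathcal Lu,w}:=\int k\,(u-u')\,\overline{(w-w')}\,dv'\,dv\,dx\,dt ,
\end{equation}
where a prime means evaluation at $(t,x,v')$. We assume that for some $0<\lambda\le\Lambda$ and all $u\in L^2_{t,x}H^s_v$,
\begin{equation}\label{ell}
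|k|\le\frac{\Lambda}{|v-v'|^{d+2s}},\qquad
\Re\seq{\mathcal Lu,u}\ge\lambda\int\frac{|u-u'|^2}{|v-v'|^{d+2s}}\,dv'\,dv\,dx\,dt .
\end{equation}
The second condition holds for instance if $\Re k\ge\lambda|v-v'|^{-d-2s}$. We let
$$
P:=Y+\mathcal L,\qquad D(P):=\{u\in L^2_{t,x}H^s_v:\ Yu+\mathcal Lu\in L^2\}.
$$

\subsubsection{Boltzmann operator with a rough background}
Here $d=3$. For $u,w\in C_c^\infty(\R^3)$ the collision operator is defined by
\begin{equation}\label{Q}
\seq{Q(g,u),w}_{L^2_v}=\iiint|v-v_*|^\gamma b(\cos\vartheta)\,g(v_*)u(v)\,\overline{(w(v')-w(v))}\,d\sigma\,dv\,dv_* .
\end{equation}
In this formula $v'=\frac12(v+v_*+|v-v_*|\sigma)$, $\vartheta$ is the angle between $\sigma\in\S^2$ and $v-v_*$, and the $\sigma$-integral is a principal value. For rougher $u$ and $w$ we use the continuous extension given by Proposition~\ref{upper}. We suppose that $b$ vanishes for $\vartheta>\pi/2$ and that
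$$
c_b\,\vartheta^{-1-2s}\le\sin\vartheta\;b(\cos\vartheta)\le c_b^{-1}\vartheta^{-1-2s}\ \text{ on }(0,\pi/2],\qquad 0\le\gamma+2s\le2 .
$$
This includes the physical hard, Maxwellian and moderately soft potentials. The background $g(t,x,v)\ge0$ is measurable and satisfies, for almost every $(t,x)$,
\begin{equation}\label{hydro}
\int g\,dv\ge m_0>0,\qquad\int g\,\big(\seq v^2+\log(1+g)\big)\,dv\le M_0 .
\end{equation}
The operator $-Q(g,\cdot)$ is coercive only up to a term of order zero. We therefore fix a large constant $K$ and consider
$$
P_g:=Y-Q(g,\cdot)+K\seq v^{\gamma+2s}.
$$

\subsection{Notations}
We write $\seq v=(1+|v|^2)^{1/2}$ and $D=-i\nabla$. The variables dual to $(t,x,v)$ are $(\tau,\xi,\eta)$. Unless stated otherwise, $\|\cdot\|$ and $\seq{\cdot,\cdot}$ refer to $L^2$ in all variables. The operator $Y$ is skew-adjoint, with $e^{hY}u=u(t+h,x+hv,v)$. After Fourier transform in $(t,x)$, $|Y|$ is the multiplication by $|\tau+v\cdot\xi|$.

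For the Boltzmann operator, $\mathcal N_\theta$ denotes the space defined by the norm
$$
\tn u_\theta:=\|\seq v^{\gamma\theta}u\|_{L^2_{t,x}H^{2s\theta}_v}+\|\seq v^{\gamma\theta}(-\Delta_{\S^2})^{s\theta}u\|+\|\seq v^{(\gamma+2s)\theta}u\| .
$$
For $\theta=1/2$ this is the usual anisotropic dissipation norm. We take $\mathcal N_{1/2}$ in place of $L^2_{t,x}H^s_v$ to define the domain of $P_g$.

\subsection{Main results and known results}

\subsubsection{Fractional Kolmogorov operator}

\begin{thm}\label{thmK}
Assume \eqref{ell}. There is $c=c(d,s)>0$ such that the following holds with $\eps:=c\,\lambda/\Lambda$. The operator $P$ is maximal accretive, and for $0<\alpha\le\frac12+\eps$,
$$
D(P^\alpha)=D(P^{*\alpha})=\{u\in L^2:\ |Y|^\alpha u\in L^2,\ |D_v|^{2s\alpha}u\in L^2\},
$$
$$
\|P^\alpha u\|\simeq\||Y|^\alpha u\|+\||D_v|^{2s\alpha}u\|\gtrsim\||D_x|^{\frac{2s\alpha}{1+2s}}u\| .
$$
The constants depend only on $d,s,\lambda,\Lambda,\alpha$. In particular,
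$$
\|\sqrt P\,u\|\simeq\||Y|^{1/2}u\|+\||D_v|^su\| .
$$
The order of $\eps$ is optimal: there is $C=C(d,s)$ such that, whenever $\lambda/\Lambda$ is small enough, some kernel satisfying \eqref{ell} has $D(P)\not\subset L^2_{t,x}H_v^{s+C\lambda/\Lambda}$.
\end{thm}

Going past $\alpha=1/2$ has a local consequence.

\begin{thm}\label{thmloc}
Let $\eps$ be as above. Let $U\subset\R\times\X$ be open, let $\mathcal B\subset\R^d$ be a ball and let $F\in L^2(U\times\mathcal B)$. Suppose that
$$
u\in L^2\big(U;H^{s(1-2\eps)}(\mathcal B)\big)\cap L^2\big(U;L^1(\R^d,\seq v^{-d-2s}dv)\big)
$$
solves $Yu+\mathcal Lu=F$ in $\mathcal D'(U\times\mathcal B)$. Then, for every $\phi\in C_c^\infty(U\times\mathcal B)$, the functions
$$
|D_v|^{s(1+2\eps)}(\phi u),\qquad|D_x|^{\frac{s(1+2\eps)}{1+2s}}(\phi u),\qquad|Y|^{\frac12+\eps}(\phi u)
$$
belong to $L^2$. Moreover $|D_v|^s(\phi u)\in L^p$ for some $p=p(d,s,\eps)>2$.
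\end{thm}

Kato \cite{Ka1} proved that $D(A^\alpha)=D(A^{*\alpha})$ for every maximal accretive $A$ and every $\alpha<1/2$. At $\alpha=1/2$ this can fail, even for operators given by sectorial forms \cite{Mc}. For second order operators with measurable coefficients, the square root problem was solved in \cite{AHLMT} in the elliptic case and in \cite{AEN} in the parabolic case. Its kinetic version is the subject of the recent preprint of Nystr\"om \cite{Ny}, and fractional elliptic operators in divergence form are treated by Haardt \cite{Haa}. As far as we know, the problem was open for kinetic operators with rough nonlocal diffusion.

For these operators, Auscher, Imbert and Niebel \cite{AIN} constructed weak solutions with $s$ derivatives in $v$ and $s/(1+2s)$ derivatives in $x$. See also \cite{AN1} for the associated function spaces and \cite{AN2} for fundamental solutions. For nonnegative kernels, bounded solutions are H\"older continuous by the work of Imbert and Silvestre \cite{IS1}. None of these results gives more than $s$ derivatives in $v$.

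Such a gain was discovered for nonlocal elliptic equations by Kuusi, Mingione and Sire \cite{KMS}. Auscher, Bortz, Egert and Saari \cite{ABES} derived it from \v Sne\u\i berg's lemma \cite{Sn}, and extended it to parabolic equations. In kinetic theory, the self-improvement results known to us concern the integrability of $\nabla_vu$ for second order equations \cite{GIMV,GIM}.

We use \v Sne\u\i berg's lemma in the same way as \cite{ABES}. The link between regularity slightly above the energy space and the square root property is also classical, see \cite{AT,AS}. In the parabolic case the starting point is a hidden coercivity, obtained by testing with the Hilbert transform in time \cite{Kap}. This is not available here, because the sign of $iY$ does not commute with $\nabla_v$. We replace it by a hypoelliptic estimate for a constant kernel, which comes from a Lyapunov functional. The method relies on nonlocality and says nothing about second order operators with measurable coefficients.

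\subsubsection{Boltzmann operator without cutoff}

\begin{thm}\label{thmB}
There is $K_0=K_0(\gamma,s,c_b,m_0,M_0)$ such that, for each $K\ge K_0$, the following holds with some $\eps>0$. This $\eps$ and all constants are uniform over the backgrounds satisfying \eqref{hydro}.

\emph{(i)} The operator $P_g$ is maximal accretive. For $0<\alpha\le\frac12+\eps$ we have $D(P_g^\alpha)=D(P_g^{*\alpha})=D(|Y|^\alpha)\cap\mathcal N_\alpha$, and
$$
\|P_g^\alpha u\|\simeq\||Y|^\alpha u\|+\tn u_\alpha\gtrsim\big\|\seq v^{\frac{\gamma\alpha}{1+2s}}\big(|D_x|^2+|v\wedge D_x|^2\big)^{\frac{s\alpha}{1+2s}}u\big\| .
$$

\emph{(ii)} Let $I$ be an open interval and $\alpha=\frac12+\eps$. Let $f\ge0$ satisfy \eqref{hydro} on $I\times\T^3$ and solve $Yf=Q(f,f)$ there in the sense of distributions. If $\one_If\in\mathcal N_{1/2-\eps}$, then for every $\phi\in C_c^\infty(I)$,
$$
\||Y|^\alpha(\phi f)\|+\tn{\phi f}_\alpha\le C_\phi\,\|\seq v^{(\gamma+2s)\alpha}f\|_{L^2(I\times\T^3\times\R^3)},
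$$
provided the right-hand side is finite.
\end{thm}

When the background is a Maxwellian, Alexandre, H\'erau and Li \cite{AHL} proved maximal hypoelliptic estimates by pseudodifferential calculus. For general backgrounds, the coercivity in $\mathcal N_{1/2}$ is due to Gressman and Strain \cite{GS} and to He \cite{He}. We know of no earlier description of $D(P_g^{1/2})$ under \eqref{hydro}.

For solutions of the nonlinear equation with enough pointwise decay in $v$, Imbert and Silvestre \cite{IS2} obtain a priori bounds on all derivatives. Part (ii) gives less regularity, but it needs no pointwise bound and uses a single weighted $L^2$ norm.

\subsection{Outline of the paper}
Section~\ref{secK} contains the constant kernel estimates, the statement of an abstract perturbation result, and the proofs of Theorems~\ref{thmK} and~\ref{thmloc} apart from optimality. Theorem~\ref{thmB} is proved in Section~\ref{secB} and the abstract result in Section~\ref{secA}. Section~\ref{secO} gives the example showing optimality. The interpolation facts that we use are collected in the Appendix.

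\section{The fractional Kolmogorov operator}\label{secK}

Let $G$ be an invertible real $d\times d$ matrix and let $\kappa>0$. We set
\begin{equation}\label{BM}
B:=\kappa+|GD_v|^{2s},\qquad M:=|GD_x|^{\frac{2s}{1+2s}},\qquad\mathcal D:=D(Y)\cap D(B).
\end{equation}
Estimates of the type of the next two lemmas are known, see \cite{Bo,LMP,AN1}. We prove them because we need constants independent of $G$ and $\kappa$.

\subsection{A Lyapunov functional}
The functional below contains a mixed term $\xi\cdot\eta$. Such terms were used by H\'erau \cite{Her} and, in the fractional case, by H\'erau, Tonon and Tristani \cite{HTT}; see also the multiplier in \cite{LMP}.

\begin{lem}\label{lyap}
The operators $B\pm Y:\mathcal D\to L^2$ are bijective, and
\begin{equation}\label{max}
\|Bu\|+\|Yu\|\le300\,\|(B\pm Y)u\|,\qquad u\in\mathcal D .
\end{equation}
Moreover $C_c^\infty$ is dense in $\mathcal D$.
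\end{lem}

\begin{proof}
The reflection $(t,x)\mapsto(-t,-x)$ exchanges the two signs, so we consider $(B+Y)u=f$. First let the Fourier transform $\hat f$ in $(x,v)$ be smooth and compactly supported. Along the line $t\mapsto(t,\xi,\eta_0-t\xi)$ the equation becomes
$$
\dot y+(\kappa+|\eta'|^{2s})\,y=\hat f,\qquad\eta':=G(\eta_0-t\xi),\quad\xi':=G\xi .
$$
We take the solution that vanishes for large negative $t$. It decays exponentially as $t\to+\infty$. Put
$$
\mu:=|\xi'|^{\frac1{1+2s}},\qquad\rho:=(|\eta'|^2+\mu^2)^{1/2},\qquad\omega:=\frac{\xi'\cdot\eta'}{|\xi'|\,\rho},
$$
with $\omega=0$ if $\xi=0$, and define
$$
\mathcal H(t):=m\,|y|^2,\qquad m:=\rho^{2s}+24\,\mu^{2s}(2+\omega).
$$
Since $|\omega|\le1$, we have $\rho^{2s}+24\mu^{2s}\le m\le73\rho^{2s}$. We claim that
\begin{equation}\label{key}
m|\eta'|^{2s}-\tfrac12\dot m\ge\tfrac12\rho^{4s}.
\end{equation}
This is clear if $\xi=0$. Otherwise $\dot\eta'=-\xi'$ gives $\dot\omega\le-\mu^{3+2s}\rho^{-3}$ and $|\frac d{dt}\rho^{2s}|\le2\rho^{2s}\mu^{2s}$. The left-hand side of \eqref{key} is thus at least
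$$
\rho^{2s}|\eta'|^{2s}+24\mu^{2s}|\eta'|^{2s}+12\mu^{3+4s}\rho^{-3}-\rho^{2s}\mu^{2s}.
$$
If $|\eta'|\ge\mu$, then $\rho^{2s}\le2|\eta'|^{2s}$. The second term absorbs the last one, and the first is at least $\rho^{4s}/2$. If $|\eta'|\le\mu$, then $\rho^2\le2\mu^2$, and the last two terms add up to at least $2\mu^{4s}\ge\rho^{4s}/2$. This proves \eqref{key}.

It follows that
$$
\dot{\mathcal H}+\rho^{4s}|y|^2\le146\,\rho^{2s}|y|\,|\hat f| .
$$
Integration in $(t,\xi,\eta_0)$ gives $\||GD_v|^{2s}u\|\le146\|f\|$. The plain energy estimate gives $\kappa\|u\|\le\|f\|$. Hence $\|Bu\|\le147\|f\|$ and $\|Yu\|\le148\|f\|$. Since $B$ and $Y$ are closed, this extends to all $f\in L^2$. Injectivity follows from $\Re\seq{(B+Y)u,u}\ge\kappa\|u\|^2$.

For the density, note that mollification in $(t,x)$ and truncation in $v$ commute with $Y$ and converge strongly in $L^2_{t,x}H_v^{2s}$. We may therefore assume that $u\in H^1_{t,x}H^{2s}_v$ has bounded support in $v$. For functions supported in a fixed ball in $v$, this norm dominates that of $\mathcal D$, and the approximation is standard.
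\end{proof}

\subsection{The kinetic spaces}
Let $S$ be the positive self-adjoint operator with
\begin{equation}\label{S}
D(S)=\mathcal D,\qquad\|Su\|^2=\|Bu\|^2+\|Yu\|^2 .
\end{equation}

\begin{lem}\label{spaces}
For $0<\theta<1$ we have $D(S^\theta)=D(|Y|^\theta)\cap D(B^\theta)$ and
$$
\|S^\theta u\|\simeq\||Y|^\theta u\|+\|B^\theta u\|\gtrsim\|M^\theta u\|,
$$
with constants depending only on $\theta$.
\end{lem}

\begin{proof}
We begin with the bound on $M^\theta u$. Take the Fourier transform in $(t,x)$ and fix $(\tau,\xi)$ with $\xi\ne0$. The substitution $v=G^T\tilde v$ reduces us to $G=\mathrm{Id}$, with $\xi$ replaced by $\xi'=G\xi$.

In the direction of $\xi'$, the projection $\one_{|Y|\le r}$ confines the velocity to an interval of length $2r/|\xi'|$. The projection $\one_{B\le r}$ confines its frequency to an interval of length $2r^{1/2s}$. The one-dimensional Hilbert--Schmidt bound yields
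$$
\|\one_{|Y|\le r}\one_{B\le r}\|^2\le\tfrac2\pi\,(r/M)^{1+1/2s}\le\tfrac14\qquad\text{if }M\ge4r .
$$
We have $1=\one_{|Y|>r}+\one_{|Y|\le r}\one_{B>r}+\one_{|Y|\le r}\one_{B\le r}$, and $M$ commutes with $Y$ and $B$. Therefore
$$
\|\one_{M\ge4r}u\|\le2\|\one_{|Y|>r}u\|+2\|\one_{B>r}u\| .
$$
We square and integrate against $r^{2\theta}dr/r$ to obtain $\|M^\theta u\|\lesssim\||Y|^\theta u\|+\|B^\theta u\|$.

The Heinz inequality bounds $\||Y|^\theta u\|$ and $\|B^\theta u\|$ by $\|S^\theta u\|$. For the converse, let $n_A(r):=\|\min(1,A/r)u\|$ and
$$
w:=\one_{B\le r}\one_{M\le r}u,\qquad w_r:=r\int_0^{1/r}e^{hY}w\,dh .
$$
Then $\|u-w\|\le n_B+n_M$, $\|Bw\|\le rn_B$ and $\|Mw\|\le rn_M$. For $0\le h\le1/r$ we also have $\|(e^{hY}-1)u\|\le2n_{|Y|}$. Since $e^{hY}$ shifts $\eta$ by $h\xi$,
$$
\|Be^{hY}w\|\le2\|Bw\|+2h^{2s}\|M^{1+2s}w\|\le2r(n_B+n_M).
$$
Finally $Yw_r=r(e^{Y/r}-1)w$. Altogether,
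$$
\|u-w_r\|+r^{-1}\|Sw_r\|\lesssim n_{|Y|}+n_B+n_M .
$$
By \eqref{Kf}, $\|S^\theta u\|\lesssim\||Y|^\theta u\|+\|B^\theta u\|+\|M^\theta u\|$, and the first part concludes the proof.
\end{proof}

\subsection{A perturbation result}
The next statement is abstract, and its proof is postponed to Section~\ref{secA}. On a Hilbert space $\mathsf H$, let $Y$ be skew-adjoint and let $B\ge\kappa>0$ be self-adjoint. Assume that $\mathcal D=D(Y)\cap D(B)$ is dense, that $B\pm Y:\mathcal D\to\mathsf H$ are bijective, and that \eqref{max} holds.

Define $S$ by \eqref{S}. Let $V_\theta:=D(B^\theta)$ and $E_\theta:=D(S^\theta)$ for $\theta\ge0$, and let $V_{-\theta}$ and $E_{-\theta}$ be their antiduals. For $u\in\mathsf H$, the element $Yu\in E_{-1}$ is defined by duality. In the setting of \eqref{BM} it is the distribution $Yu$, by the density statement of Lemma~\ref{lyap}.

\begin{prop}\label{abstract}
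Let $0<\delta<\frac12$ and $0<\lambda_0\le1\le\Lambda_0$. Let $L$ be a sesquilinear form on $V_1$ such that
\begin{align}
|\seq{Lu,w}|&\le\Lambda_0\|B^\theta u\|\,\|B^{1-\theta}w\|\quad\text{for }|\theta-\tfrac12|\le\delta,\label{H1}\\
\Re\seq{Lu,u}&\ge\lambda_0\|B^{1/2}u\|^2 .\label{H2}
\end{align}
There is $c_0=c_0(\delta,\Lambda_0)\in(0,\delta/2]$ such that the following holds with $\eps=c_0\lambda_0$.

\emph{(a)} If $u\in V_{1/2-\eps}$ and $F:=Yu+Lu\in V_{\eps-1/2}$, then $u\in E_{1/2+\eps}$ and $\|S^{1/2+\eps}u\|\lesssim\|B^{\eps-1/2}F\|$.

\emph{(b)} The operator $A=Y+L$, with domain $\{u\in V_{1/2}:Yu+Lu\in\mathsf H\}$, is maximal accretive. For $0<\alpha\le\frac12+\eps$, we have $D(A^\alpha)=D(A^{*\alpha})=E_\alpha$ and $\|A^\alpha u\|\simeq\|S^\alpha u\|$.

The constants depend only on $\delta,\lambda_0,\Lambda_0,\alpha$.
\end{prop}

In both applications we take
$$
\delta:=\tfrac14\min\big(1,\tfrac{1-s}s\big),\qquad\text{so that}\quad\tfrac s2\le2s\theta\le\tfrac{1+s}2<1\ \text{ for }|\theta-\tfrac12|\le\delta .
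$$

\subsection{Proof of Theorem~\ref{thmK}}
Take $B=\kappa+\Lambda|D_v|^{2s}$ and $L=\mathcal L+\kappa$. In \eqref{form}, write
$$
|v-v'|^{-d-2s}=|v-v'|^{-\frac d2-2s\theta}\,|v-v'|^{-\frac d2-2s(1-\theta)} .
$$
The Cauchy--Schwarz inequality gives
$$
|\seq{\mathcal Lu,w}|\le C(d,s)\,\Lambda\,\||D_v|^{2s\theta}u\|\,\||D_v|^{2s(1-\theta)}w\| .
$$
So \eqref{H1} holds with $\Lambda_0=\Lambda_0(d,s)$, and \eqref{H2} holds with $\lambda_0=c(d,s)\lambda/\Lambda$, both uniformly in $\kappa$.

By Proposition~\ref{abstract}, $P+\kappa$ is maximal accretive for every $\kappa>0$, hence so is $P$. Lemma~\ref{spaces} identifies the domains of $(P+\kappa)^\alpha$ and $(P^*+\kappa)^\alpha$, and gives
$$
\|(P+\kappa)^\alpha u\|\simeq\||Y|^\alpha u\|+\|B^\alpha u\|\gtrsim\|M^\alpha u\|
$$
uniformly in $\kappa$. We let $\kappa\to0$, using Lemma~\ref{HK}. The optimality statement is proved in Section~\ref{secO}. \qed

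\subsection{Proof of Theorem~\ref{thmloc}}
We keep the previous choices, with $\kappa=1$, and set $\varsigma=s(1-2\eps)$. We may assume that $\phi$ is real. Choose $\psi\in C_c^\infty(\mathcal B)$ equal to $1$ near the projection of $\operatorname{supp}\phi$ on $\mathcal B$. Put $u_1=\one_U\psi u$ and $u_2=\one_U(1-\psi)u$. For $w\in C_c^\infty(\R\times\X\times\R^d)$, we test the equation with $\phi w$ and find
$$
\seq{(Y+\mathcal L)(\phi u),w}=\seq{\phi F+(Y\phi)u,w}+I_1-\seq{\mathcal Lu_2,\phi w},
$$
where
$$
I_1=\seq{\mathcal L(\phi u_1),w}-\seq{\mathcal Lu_1,\phi w}=\int k\,(\phi-\phi')\Big(u_1\overline{(w-w')}-(u_1-u_1')\overline w\Big).
$$
We have $|\phi-\phi'|\lesssim\min(1,|v-v'|)$. The function $|h|^{-d-4s+2\varsigma}\min(1,|h|)^2$ is integrable on $\R^d$, because $2s-1<\varsigma<2s$. By the Cauchy--Schwarz inequality,
$$
|I_1|\lesssim\|u_1\|_{L^2H^\varsigma_v}\|w\|_{L^2H_v^\varsigma}.
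$$
The supports of $u_2$ and $\phi w$ are at positive distance in $v$, so
$$
|\seq{\mathcal Lu_2,\phi w}|\lesssim\|\seq v^{-d-2s}u\|_{L^2(U;L^1_v)}\|w\| .
$$
Thus $\phi u\in V_{1/2-\eps}$ and $(Y+\mathcal L+1)(\phi u)\in V_{\eps-1/2}$. Proposition~\ref{abstract}(a) and Lemma~\ref{spaces} give the three $L^2$ bounds.

Now let $\alpha=\frac12+\eps$ and $\varsigma'=2s\alpha/(1+2s)$. On the support of $\phi$ we have $|\tau|\lesssim|\tau+v\cdot\xi|+|\xi|$, so $\phi u\in H^{\varsigma'}_{t,x,v}$. Since also $\phi u\in L^2H_v^{2s\alpha}$, H\"older's inequality on the Fourier side gives $|D_v|^s(\phi u)\in H_{t,x,v}^{\varsigma'(1-1/2\alpha)}$. The Sobolev embedding ends the proof. \qed

\section{The Boltzmann operator without cutoff}\label{secB}

The anisotropy of $Q$ varies with $v$. We freeze it on unit cells, where Section~\ref{secK} applies with uniform constants. In the first two subsections, functions depend on $v$ only.

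\subsection{Reference weights and spaces}
Fix a real $\chi\in C_c^\infty(\R^3)$ such that the functions $\chi_j=\chi(\cdot-j)$, $j\in\Z^3$, satisfy $\sum\chi_j^2=1$. Set
$$
Ju:=(\chi_ju)_j,\qquad J^*U:=\sum_j\chi_jU_j,\qquad p_j(\eta):=\big(\seq j^2+|\eta|^2+|j\wedge\eta|^2\big)^{1/2}.
$$
Then $J^*J=1$, and $p_j$ is the weight of \cite{AHL} frozen at $v=j$. For $0\le\varsigma\le2$ and $a\in\R$, let $\mathbb N^\varsigma_a$ be the space of sequences with
$$
\sum_j\seq j^{2a}\|p_j(D)^\varsigma U_j\|^2<\infty .
$$
Let $N_a^\varsigma$ be the space of $u\in L^2_{\rm loc}$ with $\|u\|_{\varsigma,a}:=\|Ju\|_{\mathbb N_a^\varsigma}<\infty$. Finally, let $\mathcal Z$ be the family formed by the multiplication by $\seq v$ and the components of $\nabla$ and $v\wedge\nabla$.

\begin{lem}\label{N}
\emph{(i)} The map $J^*:\mathbb N^\varsigma_a\to N^\varsigma_a$ is bounded. The space $C_c^\infty$ is dense in $N_a^\varsigma$, and these spaces form a complex interpolation scale in $(\varsigma,a)$.

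\emph{(ii)} For $n=0,1,2$, we have $\|u\|_{n,a}\simeq\sum_{Z_i\in\mathcal Z}\|\seq v^aZ_1\cdots Z_nu\|$.

\emph{(iii)} For $0\le\varsigma\le1$, we have
$$
\|u\|_{\varsigma,a}\simeq\|\seq v^au\|_{H^\varsigma}+\|\seq v^a(-\Delta_{\S^2})^{\varsigma/2}u\|+\|\seq v^{a+\varsigma}u\| .
$$
\end{lem}

\begin{proof}
(i) We have $p_j(\eta+\tilde\eta)\le p_j(\eta)+\seq j|\tilde\eta|\le(1+|\tilde\eta|)p_j(\eta)$. Hence the multiplication by $\chi_j\chi_l$ is bounded for the norm $\|p_j(D)^\varsigma\cdot\|$, uniformly in $j$ and $l$. It vanishes unless $|j-l|\lesssim1$, and in that case $p_j\simeq p_l$. So $JJ^*$ is bounded on $\mathbb N_a^\varsigma$, which is the first assertion. Thus $N_a^\varsigma$ is a retract of $\mathbb N_a^\varsigma$. The latter is a weighted $L^2$ space on the Fourier side, and the other two assertions follow.

(ii) Let $\mathcal Z_j$ consist of $\seq j$ and the components of $\nabla$ and $j\wedge\nabla$. Then $\|p_j(D)^nw\|^2=\sum_{Z_i\in\mathcal Z_j}\|Z_1\cdots Z_nw\|^2$. On the support of $\chi_j$ we have $v\wedge\nabla=j\wedge\nabla+(v-j)\wedge\nabla$ and $\seq v\simeq\seq j$. So each of the families $\mathcal Z$ and $\mathcal Z_j$ is a linear combination of the other, with coefficients bounded in $C^2$ uniformly in $j$. A vector field falling on such a coefficient, or on $\chi_j$, produces a factor $O(\seq j)$, which is accounted for by the member of order zero of the family. The claim follows from the Leibniz rule, the finite overlap of the supports, and $u=\sum\chi_j(\chi_ju)$.

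(iii) Let $\mathcal O=\seq v^2-\Delta$ and $\mathcal A=\mathcal O-\Delta_{\S^2}$. By (ii), the multiplication by $\seq v^a$ is an isomorphism from $N^0_a$ onto $L^2$ and from $N^1_a$ onto $D(\mathcal A^{1/2})$. By interpolation, $\|u\|_{\varsigma,a}\simeq\|\mathcal A^{\varsigma/2}\seq v^au\|$. Now $\mathcal O$ and $\seq v^a$ commute with $\Delta_{\S^2}$, and the harmonic oscillator satisfies $\|\mathcal O^{\varsigma/2}w\|\simeq\|w\|_{H^\varsigma}+\|\seq v^\varsigma w\|$. This gives (iii).
\end{proof}

\subsection{Bounds on the collision operator}
We need an upper bound in which derivatives and weights can be moved from one factor to the other. Bounds of this kind are proved in \cite[Theorem~1.4]{He}, but they involve an $L^2$ norm of $g$, which \eqref{hydro} does not control. Like \cite{He}, we separate a collision into a rotation and a dilation around $v_*$.

Fix $v_*$ and let $z=v-v_*$. The self-adjoint operators
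$$
\Delta_*:=\sum_{i=1}^3(z\wedge\nabla)_i^2,\qquad\mathsf D:=-i\big(z\cdot\nabla+\tfrac32\big)
$$
commute. We put $R:=1-\Delta_*+|\mathsf D|$ and $\gamma_+:=\max(\gamma,0)$.

\begin{lem}\label{R}
For $0\le2s\theta\le1$ and $u\in C_c^\infty$,
$$
\|R^{s\theta}(|z|^{\gamma\theta}u)\|\lesssim\seq{v_*}^{(\gamma_++2s)\theta}\|u\|_{2s\theta,\gamma\theta}.
$$
\end{lem}

\begin{proof}
Let $\beta=\gamma/s\ge-2$. Let $\psi(z)$ be a smooth radial cutoff, equal to $1$ for $|z|\le1$ and supported in $|z|\le2$. We apply Stein's interpolation theorem at $\zeta=s\theta$ to the two families
$$
T_\zeta u=(1-\psi)|z|^{\beta\zeta}u,\qquad T'_\zeta u=\psi|z|^{\beta\zeta}u .
$$
Both are uniformly bounded on $L^2$ for $\Re\zeta=0$.

Let $\Re\zeta=1$. Since $z\wedge\nabla=v\wedge\nabla-v_*\wedge\nabla$ and $|z|\le\seq v\seq{v_*}$, we have for $|z|\ge1$
$$
|u|+|z\cdot\nabla u|+|\Delta_*u|\lesssim\min(|z|,\seq{v_*})^2\sum_{Z_i\in\mathcal Z}|Z_1Z_2u| .
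$$
In the same region,
$$
|z|^\beta\min(|z|,\seq{v_*})^2\lesssim\seq{v_*}^{\beta_++2}\seq v^\beta .
$$
Indeed, if $|z|\ge2\seq{v_*}$, then $|z|\simeq\seq v$. Otherwise $|z|^{\beta+2}\lesssim\seq{v_*}^{\beta+2}$ and $1\le\seq v\lesssim\seq{v_*}$. Radial factors commute with $\Delta_*$, so Lemma~\ref{N}(ii) gives
$$
\|RT_\zeta u\|\lesssim(1+|\zeta|)\seq{v_*}^{\beta_++2}\|u\|_{2,\beta}.
$$

Let $\Re\zeta=1/2$. We use $\|R^{1/2}w\|\lesssim\|w\|+\||z|\nabla w\|$, the bound $\beta/2\ge-1$ and Hardy's inequality. They give
$$
\|R^{1/2}T'_\zeta u\|\lesssim(1+|\zeta|)\|u\|_{H^1(|z|\le2)}\lesssim(1+|\zeta|)\seq{v_*}^{(\beta_++2)/2}\|u\|_{1,\beta/2}.
$$
By Lemma~\ref{N}(i), both $T_{s\theta}$ and $T'_{s\theta}$ map $N^{2s\theta}_{\gamma\theta}$ into $D(R^{s\theta})$ with norm $O(\seq{v_*}^{(\beta_++2)s\theta})$. Their sum is the multiplication by $|z|^{\gamma\theta}$.
\end{proof}

\begin{prop}\label{upper}
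For $|\theta-\frac12|\le\delta$ and $u,w\in C_c^\infty$,
$$
|\seq{Q(g,u),w}|\lesssim\|\seq v^2g\|_{L^1}\,\|u\|_{2s\theta,\gamma\theta}\,\|w\|_{2s(1-\theta),\gamma(1-\theta)}.
$$
\end{prop}

\begin{proof}
Fix $v_*$ and let $c=\cos(\vartheta/2)\in[2^{-1/2},1]$. The vector $v'-v_*$ has length $c|z|$ and makes the angle $\vartheta/2$ with $z$. Let $A_\vartheta w(v)$ be the average of $w(v')$ over the azimuth of $\sigma$. This operator is a dilation composed with a mean over circles. By the Funk--Hecke formula, it acts on spherical harmonics of degree $\ell$ in $z$ as
$$
A_\vartheta=c^{-3/2}e^{i\mathsf D\log c}\,\mathsf P_\ell(c),
$$
where $\mathsf P_\ell$ is the Legendre polynomial. Set $a=\gamma(1-\theta)$, $\tilde u=|z|^{\gamma\theta}u$ and $\tilde w=|z|^aw$. Since $|z|^aA_\vartheta=c^{-a}A_\vartheta|z|^a$, the integral in $(v,\sigma)$ in \eqref{Q} equals
$$
2\pi\int_0^{\pi/2}\sin\vartheta\;b(\cos\vartheta)\,\seq{\tilde u,(c^{-a}A_\vartheta-1)\tilde w}\,d\vartheta .
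$$
We have $|\mathsf P_\ell|\le1$, $|1-\mathsf P_\ell(c)|\le\ell(\ell+1)(1-c)$ and $1-c\le|\log c|\lesssim\vartheta^2$. On the joint spectrum of $\Delta_*$ and $\mathsf D$, this gives
$$
|c^{-a}A_\vartheta-1|\lesssim\min(1,\vartheta^2R),\qquad\int_0^{\pi/2}\vartheta^{-1-2s}\min(1,\vartheta^2R)\,d\vartheta\lesssim R^s .
$$
By the spectral theorem, the integral above is $O(\|R^{s\theta}\tilde u\|\,\|R^{s(1-\theta)}\tilde w\|)$. We apply Lemma~\ref{R} to both factors and integrate against $|g(v_*)|dv_*$, using $\gamma_++2s\le2$.
\end{proof}

For the lower bound we quote \cite[Theorem~1.2(1)]{He}. Let $\gamma+2s\ge0$, and let $g\ge0$ be smooth and satisfy \eqref{hydro}. Then there are $c,C>0$, depending only on $\gamma,s,c_b,m_0,M_0$, such that for all real $u\in C_c^\infty$,
\begin{equation}\label{lower}
\seq{-Q(g,u),u}\ge c\Big(\|\seq v^{\frac\gamma2}u\|_{H^s}^2+\|\seq v^{\frac\gamma2}(-\Delta_{\S^2})^{\frac s2}u\|^2\Big)-C\|\seq v^{\frac\gamma2+s}u\|^2 .
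\end{equation}
Mollification preserves \eqref{hydro}, up to doubling $M_0$, and converges in $L^1(\seq v^2dv)$. By Proposition~\ref{upper}, the smoothness of $g$ can therefore be dropped. Since $Q(g,\cdot)$ is a real operator, \eqref{lower} holds for complex $u$ after taking the real part of the left-hand side.

\subsection{Proof of Theorem~\ref{thmB}}
We return to functions of $(t,x,v)$. Take $K\ge K_0:=C+1$ and $L=-Q(g,\cdot)+K\seq v^{\gamma+2s}$. By Lemma~\ref{N}, Proposition~\ref{upper} and \eqref{lower},
\begin{equation}\label{LB}
|\seq{Lu,w}|\lesssim\tn u_\theta\tn w_{1-\theta}\quad(|\theta-\tfrac12|\le\delta),\qquad\Re\seq{Lu,u}\gtrsim\tn u_{1/2}^2 .
\end{equation}

On $\mathsf H=\ell^2(\Z^3;L^2)$, consider $\tilde Y=\bigoplus_jY$ and $\tilde B=\bigoplus_jB_j$, where
$$
B_j:=\seq j^{\gamma+2s}+\seq j^\gamma\big(|D_v|^2+|j\wedge D_v|^2\big)^s\simeq\seq j^\gamma p_j(D_v)^{2s}.
$$
Each $B_j$ has the form \eqref{BM}, with $\kappa=\seq j^{\gamma+2s}\ge1$ and $|G\eta|^2=\seq j^{\gamma/s}(|\eta|^2+|j\wedge\eta|^2)$. The constants in Lemmas~\ref{lyap} and~\ref{spaces} do not depend on $G$ and $\kappa$. Both lemmas thus hold for the direct sums, with finite sequences of test functions in place of $C_c^\infty$, and with
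$$
\tilde M=\bigoplus_j\seq j^{\frac\gamma{1+2s}}\big(|D_x|^2+|j\wedge D_x|^2\big)^{\frac s{1+2s}}.
$$
By Lemma~\ref{N}, $\|\tilde B^\theta Ju\|\simeq\tn u_\theta$ for $0\le\theta\le\frac12+\delta$. By the same lemma, the orthogonal projection $\Pi=1-JJ^*$ is bounded on $D(\tilde B^\theta)$ for $0\le\theta\le1$.

We extend $L$ to $\mathsf H$ by
$$
\seq{\tilde LU,W}:=\seq{LJ^*U,J^*W}+\seq{\tilde B\Pi U,\Pi W}.
$$
Then \eqref{H1} follows from \eqref{LB}. So does \eqref{H2}, because
$$
\Re\seq{\tilde LU,U}\gtrsim\|\tilde B^{1/2}JJ^*U\|^2+\|\tilde B^{1/2}\Pi U\|^2\ge\tfrac12\|\tilde B^{1/2}U\|^2 .
$$
Let $A$ and $\eps$ be given by Proposition~\ref{abstract}. The multiplication by $\chi_j(v)$ commutes with $e^{hY}$, and $\Pi J=0$. Hence, in the sense of distributions,
\begin{equation}\label{inter}
(\tilde Y+\tilde L)J=J(Y+L),\qquad J^*(\tilde Y+\tilde L)=(Y+L)J^* .
\end{equation}
Consequently the range of the isometry $J$ reduces $A$, and $J$ is a unitary equivalence between $P_g$ and the part of $A$ in this range. In particular $P_g$ is maximal accretive. Moreover $u\in D(P_g^\alpha)$ if and only if $Ju\in D(A^\alpha)$, and likewise for the adjoints. For $0<\alpha\le\frac12+\eps$ we obtain
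$$
\|P_g^\alpha u\|=\|A^\alpha Ju\|\simeq\||\tilde Y|^\alpha Ju\|+\|\tilde B^\alpha Ju\|\simeq\||Y|^\alpha u\|+\tn u_\alpha .
$$
This quantity dominates $\|\tilde M^\alpha Ju\|$. On the support of $\chi_j$ we have $\seq j\simeq\seq v$ and $|\xi|^2+|j\wedge\xi|^2\simeq|\xi|^2+|v\wedge\xi|^2$. This proves (i).

For (ii), take $g=f$ for $t\in I$, and any fixed profile satisfying \eqref{hydro} for $t\notin I$. Then
$$
(Y+L)(\phi f)=F:=(\partial_t\phi)f+K\seq v^{\gamma+2s}\phi f ,
$$
and $|\seq{F,w}|\le C_\phi\|\seq v^{(\gamma+2s)\alpha}\one_If\|\,\tn w_{1-\alpha}$. Taking $w=J^*W$, we see that $\|\tilde B^{\alpha-1}JF\|\lesssim C_\phi\|\seq v^{(\gamma+2s)\alpha}\one_If\|$. By \eqref{inter}, Proposition~\ref{abstract}(a) applies to $J(\phi f)$, and Lemma~\ref{spaces} gives the estimate. \qed

\section{Proof of Proposition~\ref{abstract}}\label{secA}

For $r\ge0$ we write $S_r=S+r$. By the Heinz inequality, $\|B^\theta u\|\le\|S_r^\theta u\|$ for $0\le\theta\le1$. By duality and interpolation, $\|S_r^{\theta-1}YS_r^{-\theta}\|\le1$ in the same range. Hence $\mathcal P:=Y+L$ maps $E_\theta$ into $E_{\theta-1}$ for $|\theta-\frac12|\le\delta$, and
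\begin{equation}\label{bd}
\|S_r^{\theta-1}(\mathcal P+r)S_r^{-\theta}\|\le2+\Lambda_0 .
\end{equation}

\subsection{Hidden coercivity}

\begin{lem}\label{hidden}
There is $C_2=C_2(\Lambda_0)\ge1$ such that, for all $r\ge0$, the map $\mathcal P+r:E_{1/2}\to E_{-1/2}$ is bijective and
$$
\|S_r^{1/2}u\|\le C_2\lambda_0^{-1}\|S_r^{-1/2}(\mathcal P+r)u\| .
$$
\end{lem}

\begin{proof}
Accretivity gives $r\|u\|\le\|(B\pm Y+r)u\|$. With \eqref{max}, this yields
$$
\|S_ru\|\le C_1\|(B\pm Y+r)u\|,\qquad C_1=601 .
$$
By continuity in $r$, the maps $B\pm Y+r:E_1\to E_0$ are bijective. By duality and interpolation, $B+Y+r:E_\theta\to E_{\theta-1}$ is bijective for all $0\le\theta\le1$, and
\begin{equation}\label{model}
\|S_r^\theta u\|\le C_1\|S_r^{\theta-1}(B+Y+r)u\| .
\end{equation}

Let $u\in E_{1/2}$, $n=\|S_r^{1/2}u\|$ and $\varphi=\|S_r^{-1/2}(\mathcal P+r)u\|$. By density, $\Re\seq{Yu,u}=0$, so \eqref{H2} gives $\lambda_0\|B^{1/2}u\|^2\le\varphi n$. We insert $(B+Y+r)u=(\mathcal P+r)u+(B-L)u$ in \eqref{model}:
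$$
n\le C_1\varphi+C_1(1+\Lambda_0)\|B^{1/2}u\|\le C_1\varphi+C_1(1+\Lambda_0)(\varphi n/\lambda_0)^{1/2}.
$$
Young's inequality gives the estimate, with $C_2=2C_1+C_1^2(1+\Lambda_0)^2$. The hypotheses are invariant under $(Y,L)\mapsto(-Y,L^*)$. So the adjoint map is also bounded from below, and bijectivity follows.
\end{proof}

\subsection{Leaving the energy space}
We now prove \v Sne\u\i berg's lemma in our setting, keeping track of the constants. Let $c_0:=\delta/(8C_2(2+\Lambda_0))$ and $\eps=c_0\lambda_0$.

\begin{lem}\label{sne}
For $r\ge0$ and $|\theta-\frac12|\le2\eps$, the map $\mathcal P+r:E_\theta\to E_{\theta-1}$ is bijective, and
\begin{equation}\label{res}
\|S_r^\theta u\|\le2C_2\lambda_0^{-1}\|S_r^{\theta-1}(\mathcal P+r)u\| .
\end{equation}
\end{lem}

\begin{proof}
Let $T(\zeta)=S_r^{\zeta-1}(\mathcal P+r)S_r^{-\zeta}$. The imaginary powers of $S_r$ are unitary, so \eqref{bd} gives $\|T(\zeta)\|\le2+\Lambda_0$ for $|\Re\zeta-\frac12|\le\delta$. The function $\seq{T(\zeta)u,w}$ is holomorphic when $u$ and $w$ have bounded spectral support for $S$. By the Schwarz lemma,
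$$
\|T(\theta)-T(\tfrac12)\|\le2(2+\Lambda_0)\,\delta^{-1}|\theta-\tfrac12|\le\lambda_0/(2C_2).
$$
Lemma~\ref{hidden} gives $\|T(\frac12)^{-1}\|\le C_2/\lambda_0$, and we conclude with a Neumann series.
\end{proof}

\subsection{End of the proof}
Let $u\in V_{1/2-\eps}$, and suppose that $F=\mathcal Pu\in E_{\theta-1}$ for some $\theta\in[\frac12,\frac12+2\eps]$. Then
$$
(B+Y)u=F+(B-L)u\in E_{-1/2-\eps}.
$$
The map $B+Y$ is injective on $E_0$ and sends $E_{1/2-\eps}$ onto $E_{-1/2-\eps}$. Hence $u\in E_{1/2-\eps}$. By Lemma~\ref{sne}, there is $\tilde u\in E_\theta$ with $\mathcal P\tilde u=F$, and $\mathcal P$ is injective on $E_{1/2-\eps}$. So $u=\tilde u\in E_\theta$. Taking $\theta=\frac12+\eps$ and using \eqref{res} with $r=0$ proves (a).

From now on $\theta=\frac12+2\eps$. The preceding argument shows that $D(A)\subset E_\theta$. In particular $A$ is accretive. By Lemma~\ref{hidden}, $A+r$ is bijective for all $r\ge0$, so $A$ is maximal accretive and invertible.

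For $u\in D(A)$ and $r>0$, \eqref{res} gives
\begin{equation}\label{Jc}
\|S^\theta u\|\lesssim r^{\theta-1}\|(A+r)u\|\le r^\theta\big(\|u\|+r^{-1}\|Au\|\big).
\end{equation}
Conversely, let $u\in E_\theta$ and $u_r=r(A+r)^{-1}u$. Then $Au_r=r(u-u_r)$ and $(\mathcal P+r)(u-u_r)=\mathcal Pu$. Using \eqref{res}, and then \eqref{bd} with $r=0$, we get
\begin{equation}\label{Kc}
\|u-u_r\|+r^{-1}\|Au_r\|\le2r^{-\theta}\|S_r^\theta(u-u_r)\|\lesssim r^{-\theta}\|S^{\theta-1}\mathcal Pu\|\lesssim r^{-\theta}\|S^\theta u\| .
\end{equation}
By \eqref{Jc} and \eqref{Kc}, Lemma~\ref{reit} applies to $E_\theta$. Together with Lemma~\ref{HK}, it gives for $0<\alpha<\theta$
$$
E_\alpha=(\mathsf H,E_\theta)_{\alpha/\theta,2}=(\mathsf H,D(A))_{\alpha,2}=D(A^\alpha).
$$
The norms are equivalent, with constants depending only on $\delta,\lambda_0,\Lambda_0,\alpha$.

Finally, the operator associated with $(-Y,L^*)$ is maximal accretive. It is contained in $A^*$, because its domain and $D(A)$ lie in $E_{1/2}$. It therefore equals $A^*$, and $D(A^{*\alpha})=E_\alpha$. \qed

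\section{Optimality of the gain}\label{secO}

We prove the last statement of Theorem~\ref{thmK}. After multiplying the kernel by a constant, we may assume $\lambda=1$. Let $a$ be a real, even, bounded function supported in $\{1\le|y|\le2\}$, and let
$$
k(v,v')=\frac{1+i\,a\big(\log(|v'|/|v|)\big)}{|v-v'|^{d+2s}} .
$$
This kernel is symmetric in $(v,v')$ and satisfies \eqref{ell} for any $\Lambda\ge1+\|a\|_\infty$.

Let $p=s-d/2$, $0<\nu<s/2$, $\varrho=p+\nu+i$ and $u(v)=|v|^\varrho$. Then $u$ belongs to $H^s_{\rm loc}\cap L^1(\seq v^{-d-2s}dv)$, and it is not in $H^{s+\nu}$ near the origin. For $v\ne0$,
$$
\mathcal Lu=2\,\mathrm{p.v.}\!\int k\,(u-u')\,dv'=2(m_0+i\,m_a)|v|^{\varrho-2s}.
$$
Here $m_0$ is the contribution of the real part of $k$, and it is bounded uniformly in $\nu$. The other coefficient is
$$
m_a=\int a(y)q(y)(1-e^{\varrho y})\,dy,\qquad q(y):=e^{dy}\int_{\S^{d-1}}|e_1-e^y\omega|^{-d-2s}d\omega .
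$$
Since $q(-y)=e^{2py}q(y)$, we find
$$
m_a=2\int_1^2a(y)q(y)e^{py}\Big(\cosh py-\cosh\nu y\,\cos y-i\sinh\nu y\,\sin y\Big)dy .
$$
The functions $\cosh py-\cos y$ and $y\sin y$ are linearly independent on $[1,2]$. We choose $a|_{[1,2]}$ in their real span. On this plane, the map $a\mapsto(\Re m_a,-\nu^{-1}\Im m_a)$ converges to a Gram matrix as $\nu\to0$, and this matrix is invertible. For small $\nu$ we can therefore solve $m_a=im_0$ with $\|a\|_\infty\le C(d,s)/\nu$.

With this choice, the distribution $\mathcal Lu$ is supported at the origin. It is homogeneous of the non-real degree $\varrho-2s$, so it vanishes.

Let $\psi\in C_c^\infty(\R^d)$ equal $1$ on the unit ball. For $|v|<1/2$, the function $\mathcal L(\psi u)=-\mathcal L((1-\psi)u)$ is bounded. For $|v|>1/4$, the function $\psi u$ is smooth and $k$ is the standard kernel near the diagonal, so $\mathcal L(\psi u)=O(\seq v^{-d-2s})$. Hence, for any nonzero $\phi\in C_c^\infty(\R\times\X)$,
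$$
\phi\,\psi u\in D(P),\qquad\phi\,\psi u\notin L^2_{t,x}H_v^{s+\nu}.
$$
For large $\Lambda$ we take $\nu=2C(d,s)/\Lambda$, which ensures $1+\|a\|_\infty\le\Lambda$. This completes the proof of Theorem~\ref{thmK}. The same example shows that the gain in Theorem~\ref{thmloc} has the optimal order. \qed

\appendix
\section{Interpolation tools}

Let $A\ge0$ be self-adjoint and $0<\theta<1$. The spectral theorem gives
\begin{equation}\label{Kf}
\begin{gathered}
\|A^\theta u\|^2\simeq\int_0^\infty r^{2\theta}\|\min(1,A/r)u\|^2\frac{dr}r,\\
\|\min(1,A/r)u\|\simeq\inf_{w\in D(A)}\big(\|u-w\|+r^{-1}\|Aw\|\big),
\end{gathered}
\end{equation}
with constants depending only on $\theta$. Suppose that $A$ is invertible and that $D(A)$ is normed by $\|Au\|$. Then $D(A^\theta)$ is the real interpolation space $(\mathsf H,D(A))_{\theta,2}$, and also the complex one.

\begin{lem}\label{HK}
Let $A$ be maximal accretive and $0<\alpha<1$.

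\emph{(i)} For $\kappa>0$ we have $D((A+\kappa)^\alpha)=D(A^\alpha)$. On this space, $(A+\kappa)^\alpha u\to A^\alpha u$ as $\kappa\to0$.

\emph{(ii)} If $A$ is invertible, then $D(A^\alpha)=D(|A|^\alpha)=(\mathsf H,D(A))_{\alpha,2}$, where $|A|=(A^*A)^{1/2}$. The norms are equivalent, with constants depending only on $\alpha$.
\end{lem}

Part (i) is in \cite[Section~3.1]{Has}. Part (ii) follows from Kato's extension of the Heinz inequality \cite{Ka2}, applied in both directions to $A$ and $|A|$.

\begin{lem}[Reiteration, {\cite[Theorem~3.5.3]{BL}}]\label{reit}
Let $X_1\subset X\subset X_0$ be Banach spaces and $0<\theta<1$. Suppose that for all $r>0$,
\begin{align*}
\|u\|_X&\le Cr^\theta\big(\|u\|_{X_0}+r^{-1}\|u\|_{X_1}\big),&&u\in X_1,\\
\inf_{w\in X_1}\big(\|u-w\|_{X_0}+r^{-1}\|w\|_{X_1}\big)&\le Cr^{-\theta}\|u\|_X,&&u\in X .
\end{align*}
Then $(X_0,X)_{\alpha/\theta,2}=(X_0,X_1)_{\alpha,2}$ for $0<\alpha<\theta$. The norms are equivalent, with constants depending only on $C,\theta,\alpha$.
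\end{lem}

\begin{thebibliography}{99}
\bibitem{AS} M.~S. Agranovich, A.~M. Selitskii, Fractional powers of operators corresponding to coercive problems in Lipschitz domains, \emph{Funct. Anal. Appl.} 47 (2013).
\bibitem{AHL} R. Alexandre, F. H\'erau, W.-X. Li, Global hypoelliptic and symbolic estimates for the linearized Boltzmann operator without angular cutoff, \emph{J. Math. Pures Appl.} 126 (2019).
\bibitem{ABES} P. Auscher, S. Bortz, M. Egert, O. Saari, Nonlocal self-improving properties: a functional analytic approach, \emph{Tunisian J. Math.} 1 (2019).
\bibitem{AEN} P. Auscher, M. Egert, K. Nystr\"om, $L^2$ well-posedness of boundary value problems for parabolic systems with measurable coefficients, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, The solution of the Kato square root problem for second order elliptic operators on $\R^n$, \emph{Ann. of Math.} 156 (2002).
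\bibitem{AIN} P. Auscher, C. Imbert, L. Niebel, Weak solutions to Kolmogorov--Fokker--Planck equations: regularity, existence and uniqueness, arXiv:2403.17464.
\bibitem{AN1} P. Auscher, L. Niebel, Kinetic Sobolev spaces, arXiv:2603.17491.
\bibitem{AN2} P. Auscher, L. Niebel, Existence and upper bounds of fundamental solutions to kinetic equations with rough non-local diffusion, arXiv:2610.06214.
\bibitem{AT} P. Auscher, Ph. Tchamitchian, \emph{Square root problem for divergence operators and related topics}, Ast\'erisque 249 (1998).
\bibitem{BL} J. Bergh, J. L\"ofstr\"om, \emph{Interpolation spaces. An introduction}, Springer, 1976.
\bibitem{Bo} F. Bouchut, Hypoelliptic regularity in kinetic equations, \emph{J. Math. Pures Appl.} 81 (2002).
\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot, A. Vasseur, Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation, \emph{Ann. Sc. Norm. Super. Pisa} 19 (2019).
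\bibitem{GS} P. Gressman, R. Strain, Sharp anisotropic estimates for the Boltzmann collision operator and its entropy production, \emph{Adv. Math.} 227 (2011).
\bibitem{GIM} J. Guerand, C. Imbert, C. Mouhot, Gehring's lemma for kinetic Fokker--Planck equations, arXiv:2410.04933.
\bibitem{Haa} L. Haardt, The Kato square root property for fractional elliptic operators in divergence form, arXiv:2611.06391.
\bibitem{Has} M. Haase, \emph{The functional calculus for sectorial operators}, Birkh\"auser, 2006.
\bibitem{He} L.-B. He, Sharp bounds for Boltzmann and Landau collision operators, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018); arXiv:1604.06981.
\bibitem{Her} F. H\'erau, Short and long time behavior of the Fokker--Planck equation in a confining potential and applications, \emph{J. Funct. Anal.} 244 (2007).
\bibitem{HTT} F. H\'erau, D. Tonon, I. Tristani, Short time diffusion properties of inhomogeneous kinetic equations with fractional collision kernel, arXiv preprint (2017).
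\bibitem{IS1} C. Imbert, L. Silvestre, The weak Harnack inequality for the Boltzmann equation without cut-off, \emph{J. Eur. Math. Soc.} 22 (2020).
\bibitem{IS2} C. Imbert, L. Silvestre, Global regularity estimates for the Boltzmann equation without cut-off, \emph{J. Amer. Math. Soc.} 35 (2022).
\bibitem{Kap} S. Kaplan, Abstract boundary value problems for linear parabolic equations, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966).
\bibitem{Ka1} T. Kato, Fractional powers of dissipative operators, \emph{J. Math. Soc. Japan} 13 (1961).
\bibitem{Ka2} T. Kato, A generalization of the Heinz inequality, \emph{Proc. Japan Acad.} 37 (1961).
\bibitem{KMS} T. Kuusi, G. Mingione, Y. Sire, Nonlocal self-improving properties, \emph{Anal. PDE} 8 (2015).
\bibitem{LMP} N. Lerner, Y. Morimoto, K. Pravda-Starov, Hypoelliptic estimates for a linear model of the Boltzmann equation without angular cutoff, \emph{Comm. Partial Differential Equations} 37 (2012).
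\bibitem{Mc} A. McIntosh, On the comparability of $A^{1/2}$ and $A^{*1/2}$, \emph{Proc. Amer. Math. Soc.} 32 (1972).
\bibitem{Ny} K. Nystr\"om, The kinetic Kato square root problem, arXiv:2611.03104.
\bibitem{Sn} I.~Ya. \v Sne\u\i berg, Spectral properties of linear operators in interpolation families of Banach spaces, \emph{Mat. Issled.} 9 (1974).
\end{thebibliography}

\end{document}
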